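\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\Gr{{\sf{Gr}}}
\newcommand\Gm{{\mathbb{G}_m}}
\newcommand\bA{{\mathbb{A}}}
\newcommand\bW{{\mathbb{W}}}
\renewcommand\P{{\mathbb{P}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\bZ{{\mathbb{Z}}}
\renewcommand\O{{\mathcal{O}}}
\newcommand\sA{{\mathcal{A}}}
\newcommand\sB{{\mathcal{B}}}
\newcommand\sC{{\mathcal{C}}}
\newcommand\sE{{\mathcal{E}}}
\newcommand\sF{{\mathcal{F}}}
\newcommand\sL{{\mathcal{L}}}
\newcommand\sM{{\mathcal{M}}}
\newcommand\sN{{\mathcal{N}}}
\newcommand\sU{{\mathcal{U}}}
\newcommand\sV{{\mathcal{V}}}
\newcommand\sZ{{\mathcal{Z}}}
\newcommand\sfG{{\sf{G}}}
\newcommand\m{{\mathfrak{m}}}
\newcommand\fp{{\mathfrak{p}}}
\newcommand\fX{{\mathfrak{X}}}
\newcommand\hR{{\widehat{R}}}
\newcommand\ul{{\underline{\lambda}}}
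\newcommand\ttimes{\mathbin{\tilde{\times}}}
\newcommand\sEnd{{\mathcal{E}nd}}
\newcommand\sHom{{\mathcal{H}om}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Cl{Cl}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\Frac{Frac}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\begin{document}

\setcounter{tocdepth}{1}

\title[Exotic t-structures and singular symplectic varieties]{Exotic t-structures and derived equivalences for singular symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct exotic t-structures over any projective variety with symplectic singularities. Such a variety usually has no crepant resolution. We show that its crepant partial resolutions all become derived equivalent once their structure sheaves are replaced by suitable Cohen--Macaulay orders. This modification changes nothing over the smooth locus.

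As one application we prove Kawamata's D-equivalence conjecture for projective symplectic orbifolds with terminal singularities. As another we obtain exotic t-structures on the modified derived categories of convolution varieties in the affine Grassmannian, for every semisimple group and every sequence of dominant coweights.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a complex semisimple group and $\Gr = G((z))/G[[z]]$ its affine Grassmannian. A sequence $\ul$ of dominant coweights with sum $\lambda$ determines a convolution morphism
$$m\colon \Gr^{\ul} = \Gr^{\lambda_1} \ttimes \cdots \ttimes \Gr^{\lambda_s} \longrightarrow \Gr^{\lambda}$$
onto a Schubert variety. For constructible sheaves this morphism is well understood. It is semismall, and by geometric Satake the direct image of the intersection cohomology sheaf does not depend on the order of the $\lambda_i$.

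For coherent sheaves one would like a t-structure on $\Gr^{\ul}$ which is controlled by $m$, together with derived equivalences which permute the $\lambda_i$. Cautis and Koppensteiner \cite{CKo} constructed such ``exotic'' t-structures for fundamental coweights in type A, and they raised the problem of treating arbitrary $\Gr^{\ul}$.

The main obstacle is that $\Gr^{\ul}$ is singular unless every $\lambda_i$ is minuscule or zero. The same obstacle appears throughout symplectic algebraic geometry. The minimal model program provides $\Q$-factorial terminalizations of any variety with symplectic singularities, but these are rarely smooth. In this paper we construct exotic t-structures and derived equivalences without any smoothness assumption.

\subsection{Enhancements}

The derived category of a singular variety is often too small for the purposes of birational geometry. For quotient singularities the accepted remedy is to pass to the associated smooth stack \cite{Kw1}. We use a remedy which makes sense for other singularities.

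An \emph{enhancement} of a variety $Z$ is a reflexive sheaf $\sE$, given \'etale locally and up to local isomorphism, which is locally free on the smooth locus and for which $\sEnd(\sE)$ is Cohen--Macaulay. The local categories of $\sEnd(\sE)$-modules glue canonically and give a bounded derived category $D(Z,\sE)$. Over the smooth locus this is the usual derived category of coherent sheaves.

{\bf Example.} Let $\Gamma \subset Sp_{2n}$ be a finite group and $q\colon \bA^{2n} \to Z = \bA^{2n}/\Gamma$ the quotient map. Then $\sE = q_*\O$ is an enhancement, and $D(Z,\sE)$ is the derived category of the stack $[\bA^{2n}/\Gamma]$.

Our main result is Theorem \ref{thm:main}. Let $Y$ be a projective variety with symplectic singularities, and take any finite collection of projective crepant partial resolutions $\pi\colon Z \to Y$. Then $Y$ and all the $Z$ have compatible enhancements such that each functor
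$$R\pi_*\colon D(Z,\sE) \longrightarrow D(Y,\sE)$$
is an equivalence. In particular the categories $D(Z,\sE)$ are all equivalent. The exotic t-structure on $D(Z,\sE)$ is the one which corresponds to the standard t-structure on $D(Y,\sE)$.

\subsection{Flops and convolution varieties}

On a terminal variety our enhancement does not depend on the contraction used to build it. We can therefore compose the equivalences along a sequence of flops. This shows that birational projective symplectic varieties with $\Q$-factorial terminal singularities have equivalent enhanced derived categories (Theorem \ref{thm:flops}).

For orbifolds the enhancement turns out to be the expected one. We deduce that if $X$ and $X^+$ are birational projective symplectic varieties with terminal quotient singularities, then the associated smooth stacks satisfy
$$D^b(\fX) \cong D^b(\fX^+)$$
(Corollary \ref{cor:orbifolds}). This is Kawamata's D-equivalence conjecture \cite{Kw1} for these orbifolds. No classification of them is used.

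The main theorem also applies to $Y = \Gr^\lambda$. It gives exotic t-structures on $D(\Gr^{\ul},\sE)$ for all $G$ and all $\ul$, and t-exact equivalences between any two sequences with the same sum (Theorem \ref{thm:convolution}). This includes the types $E_8$, $F_4$ and $G_2$, where no nontrivial convolution variety is smooth.

\subsection{The work of Bezrukavnikov, Kaledin and others}

Exotic t-structures originate in the work of Bezrukavnikov and Mirkovi\'c on the Springer resolution \cite{BM}. Bezrukavnikov and Kaledin introduced Frobenius-constant quantizations in characteristic $p$ and used them to prove the McKay correspondence for symplectic resolutions \cite{BK1,BK2}. Kaledin \cite{Ka2} then showed that any smooth symplectic resolution carries a tilting bundle, and that any two resolutions are derived equivalent, \'etale locally on the base. Our overall strategy is his: quantize a twistor deformation in characteristic $p$, avoid a bounded number of bad parameters, and lift to characteristic zero by rigidity.

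For resolutions of Coulomb branches, and of type A affine Schubert varieties, tilting bundles are described in \cite{We} and \cite{DK}. The D-equivalence conjecture for hyperk\"ahler manifolds of known deformation types has been approached through hyperholomorphic bundles \cite{MSYZ,DWZ}. All of these results concern smooth varieties. In the singular case, Losev \cite{Lo} proved derived localization in characteristic zero for quantizations of terminalizations of symplectic quotient singularities. Our theorem is also a higher dimensional symplectic analogue of results on singular threefolds \cite{Ch,VdB,IW}.

One recent theorem is essential for the generality we reach: every symplectic singularity is formally conical \cite{XZG}. This was conjectured by Kaledin, and had been proved under a smoothability assumption in \cite{NO}. For affine Schubert varieties it is classical.

\subsection{Smooth vs.\ singular}

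Three steps require new arguments.

First, a quantization of a singular variety is not an Azumaya algebra and gives no vector bundle. We work with the order itself. The singular locus of a terminal symplectic variety has codimension at least four, which is exactly enough for the order to deform uniquely.

Second, Kaledin bounds the number of bad parameters by a dimension count which uses the Azumaya property at every point. We instead take an ultraproduct over $p$ and use the finiteness of a Poisson center. This produces a Morita equivalence between translates of the quantization, in the spirit of \cite{BPW}.

Third, the local constructions have to be glued, although they come from unrelated symplectic forms. In characteristic $p$ the forms in question are exact, and their primitives can be joined by a straight line. The order is constant along this line. Proper base change then carries the glued object to characteristic zero.

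\subsection{Further remarks}

We do not answer everything that is asked in \cite{CKo}. On a singular variety our t-structure lives on the enhanced category and not on the usual one. We construct equivalences between convolution varieties, but not an affine braid group action. These points are discussed in Section \ref{sec:final}.

\section{Preliminaries}

Varieties are over $\C$ unless another base is named. For sheaves, CM means maximal Cohen--Macaulay. A subscript $V$ or $R$ denotes base change to $V$ or $\Spec R$. We call a sheaf \emph{acyclic} if it has no higher cohomology.

\subsection{Symplectic singularities}

A normal variety is \emph{symplectic} if its smooth locus carries a symplectic form which extends to a regular form on a resolution \cite{Be}. A variety has \emph{symplectic singularities} if it is locally symplectic. A \emph{cone} is an affine symplectic variety $C$ such that $\C[C]$ is nonnegatively graded, its degree zero part is $\C$, and the form is homogeneous of weight $w>0$. A \emph{crepant model} of $Y$ is a normal variety with a projective birational crepant morphism to $Y$.

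We use the following facts about a variety $Y$ with symplectic singularities.
\begin{enumerate}
\item[(S1)] The singularities of $Y$ and of its crepant models are symplectic, hence rational and Gorenstein \cite{Be}. Each crepant model is dominated by a $\Q$-factorial terminal one \cite{BCHM}. Any two terminal crepant models are isomorphic in codimension one.
\item[(S2)] If $Y$ is terminal then its singular locus has codimension at least $4$ \cite{Na1}.
\item[(S3)] Every irreducible Poisson subvariety of a symplectic variety is generically symplectic \cite{Ka1}.
\item[(S4)] Every exceptional divisor of a crepant model maps onto a subvariety of codimension $2$. Indeed, the restriction of the form to the divisor has corank one and is generically pulled back from the image \cite[Lemma 2.9]{Ka1}.
\item[(S5)] The completion of $Y$ at any point is isomorphic to the completion of a cone at its vertex \cite[Theorem 6.2]{XZG}. By Artin approximation \cite{Ar} the same holds for henselizations.
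\end{enumerate}

We also use the standard relation between depth and local cohomology. Let $\sM$ be a CM sheaf on a CM scheme $T$, and let $j\colon U \to T$ be an open subset whose complement has codimension at least $e \ge 2$. Then
\begin{equation}\label{eq:depth}
j_*j^*\sM = \sM \qquad \text{and} \qquad R^ij_*j^*\sM = 0 \ \text{ for } 0 < i \le e-2.
\end{equation}

\subsection{Enhanced derived categories}\label{sec:enh}

An \emph{enhancement} $\sE$ of a normal Gorenstein variety $Z$ is a collection of nonzero reflexive sheaves $\sE_i$, on the members of an \'etale cover, such that
\begin{enumerate}
\item $\sE_i$ and $\sE_j$ are \'etale locally isomorphic on the overlap, and
\item $\sE_i$ is locally free on the smooth locus and $\sEnd(\sE_i)$ is CM.
\end{enumerate}
Two enhancements are identified if they are locally isomorphic.

The bimodules $\sHom(\sE_i,\sE_j)$ are invertible, and composition provides the cocycle condition. Hence the stacks of right $\sEnd(\sE_i)$-modules glue on the \'etale site of $Z$. No choice of isomorphisms between the $\sE_i$ is involved. We write $D(Z,\sE)$ for the derived category of complexes of such modules with bounded coherent cohomology. Over the smooth locus, the functors $\sHom(\sE_i,-)$ identify these modules with $\O$-modules.

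Let $\rho\colon Z \to Z^+$ be a morphism of crepant models. Enhancements $\sE$ and $\sE^+$ are \emph{compatible} if the following holds. The sheaves $\sE_i$ are given on the preimages of an \'etale cover of $Z^+$, and are isomorphic on overlaps locally over $Z^+$. They restrict to the $\sE_i^+$ over the smooth locus of $Z^+$, and $\rho_*\sEnd(\sE_i) = \sEnd(\sE_i^+)$.

In this case there are adjoint functors $L\rho^*$ and $R\rho_*$ between the unbounded derived categories with quasi-coherent cohomology. Whether the unit and counit are isomorphisms can be checked \'etale locally on $Z^+$.

\subsection{Rigid orders}

Let $R$ be a Noetherian ring. A pair $(T,U)$ is \emph{admissible} if $T$ is a normal CM scheme, projective over $R$, with $\O_T$ acyclic, and $j\colon U \to T$ is a regular open subset whose complement has codimension at least $4$.

A \emph{rigid order} is an acyclic coherent $\O_T$-algebra $\sA \supset \O_T$ which is Azumaya on $U$ and such that $\sA$ and $\sA/\O_T$ are CM. By \eqref{eq:depth},
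\begin{equation}\label{eq:rigid}
H^1(U,\sA/\O) = H^2(U,\sA/\O) = 0.
\end{equation}
We say that $\sA$ \emph{generates} if $R\Gamma(\sF)=0$ implies $\sF=0$, for all complexes $\sF$ of $\sA$-modules with quasi-coherent cohomology.

The modules $\sA \otimes N$, with $N$ a line bundle, are compact generators of this derived category. So $\sA$ generates if and only if they all lie in the thick subcategory generated by $\sA$. It follows that generation is preserved by flat base change in $R$. It also descends along faithfully flat base change, and can be checked on the local rings of $R$.

\begin{Lemma}\label{lem:tilting}
Let $\sA$ be an acyclic coherent algebra which generates, and let $A = \Gamma(\sA)$. Then $R\Gamma$ is an equivalence onto the derived category of $A$-modules. It identifies the subcategories of bounded coherent complexes.
\end{Lemma}
\begin{proof}
The first claim holds because $\sA$ is a compact generator without higher self-extensions. If $R\Gamma(\sF)$ is bounded coherent then so is $R\Gamma(\sF \otimes N)$ for every line bundle $N$, by the remark above. Beilinson's resolution on an ambient projective space then shows that $\sF$ is bounded coherent. The converse is clear.
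\end{proof}

Now suppose $R$ is complete local and $u \in \m_R$ is a nonzerodivisor on $T$. Assume that the zero locus $(\bar T,\bar U)$ of $u$ is also admissible. A \emph{lift} of a rigid order $\bar\sA$ on $\bar T$ is a coherent algebra $\sA$ on $T$ such that $\sA/u \cong \bar\sA$ and $u$ is a nonzerodivisor on $\sA|_U$.

\begin{Lemma}\label{lem:lift}
A lift $\sA$ exists, is unique up to isomorphism, and is a rigid order. If $\bar\sA$ generates then so does $\sA$. If $\rho\colon T \to T^+$ is a morphism of projective $R$-schemes with $R^{>0}\rho_*\bar\sA = 0$, then $R^{>0}\rho_*\sA=0$.
\end{Lemma}
\begin{proof}
By \eqref{eq:rigid}, the Azumaya algebra $\bar\sA|_{\bar U}$ extends to a compatible system of Azumaya algebras $\sA_i$ modulo $u^i$, uniquely up to isomorphism. Since $R^1j_*j^*\bar\sA=0$, the sheaves $j_*\sA_i$ form a flat formal deformation of $\bar\sA$. Grothendieck's existence theorem algebraizes it to a lift $\sA$.

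Every closed point of $T$ lies in $\bar T$. Hence $\sA$ and $\sA/\O$ are CM, and the vanishing of higher cohomology and of higher direct images follows from Nakayama's lemma.

In particular $\sA$ is locally free on $U$. The locus where it fails to be Azumaya is cut out by the determinant of $\sA \otimes \sA^{op} \to \sEnd(\sA)$, and is disjoint from $\bar U$. The closure of a component of this locus would meet $\bar T$ in a subset of codimension at most one in $\bar T$, and so would meet $\bar U$. Thus $\sA$ is Azumaya on $U$.

Let $\sA^*$ be another lift. The surjections $\bar\sA \to u^i\sA^*/u^{i+1}\sA^*$ are injective on $\bar U$, hence injective. So $\sA^*/u^i = j_*j^*(\sA^*/u^i) \cong j_*\sA_i$ compatibly in $i$, and therefore $\sA^* \cong \sA$.

Finally, let $N$ be a line bundle and let $\sF$ be the cone of the counit
$$R\Gamma(\sA \otimes N) \otimes^L_{\Gamma(\sA)} \sA \longrightarrow \sA \otimes N.$$
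It is bounded above and coherent, and $R\Gamma(\sF)=0$. If $\bar\sA$ generates then the derived restriction of $\sF$ to $\bar T$ vanishes, so $\sF=0$. Hence $\sA$ generates.
\end{proof}

We need one consequence. Let $R$ be of finite type over an algebraically closed field $k$, let $(T,U)$ be admissible, and fix a closed point $y$ of $\Spec R$. For a $k$-algebra $B$ put
$$\hR_B = \varprojlim \, (R/\m_y^i \otimes_k B).$$
Given fields $K_0, K_1 \supset k$, call algebras on $T_{\hR_{K_0}}$ and $T_{\hR_{K_1}}$ \emph{equivalent} if they become isomorphic over $\hR_K$ for some common extension $K$ over $k$. This is an equivalence relation.

\begin{Lemma}\label{lem:constant}
\begin{enumerate}
\item Two coherent algebras on $T$ whose completions at $y$ are equivalent are isomorphic over an \'etale neighborhood of $y$.
\item Let $B$ be a Dedekind domain over $k$, and $\sA$ a coherent algebra on $T_{\hR_B}$ which is locally free over $U$. If the fiber of $\sA$ at a closed point of $\Spec B$ is a rigid order, then it is equivalent to the generic fiber.
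\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), Artin approximation gives an isomorphism over an \'etale neighborhood of $y$ defined over $K$. Spread it out over a finitely generated $k$-subalgebra of $K$ and specialize to a $k$-point.

For (2), write the completion of $B$ as $K[[u]]$ with $K \supset k$. Over $\hR_K[[u]]$, both $\sA$ and the constant family are lifts of the closed fiber. They are isomorphic by Lemma \ref{lem:lift}. Now pass to $K((u))$.
\end{proof}

\subsection{Quantizations}\label{sec:quant}

Let $k$ be algebraically closed of characteristic $p>2$. A prime denotes the Frobenius twist, and $F\colon U \to U'$ is the relative Frobenius. Let $(U,\omega)$ be a smooth symplectic variety of dimension $2n$ over $k$.

By a \emph{quantization} we always mean a Frobenius-constant one. This is a flat complete sheaf of $k[[h]]$-algebras $\O_h$ deforming the Poisson algebra $\O_U$, together with an isomorphism of $\O_{U'}[[h]]$ onto its center. For a function $f$ with lift $\tilde f$, the central element $f'$ corresponding to $f^p$ is required to equal $\tilde f^p$ modulo $h^{p-1}$.

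A quantization is \emph{even} if it is equipped with an $\O_{U'}$-linear anti-involution $\tau$ which is the identity modulo $h$ and satisfies $\tau(h)=-h$.

Let $A_h$ be the Weyl algebra over $k[[h]]$ on generators $x_i,y_i$, modulo the relations $x_i^p=y_i^p=0$. Put $A_0=A_h/h$. Let $\sfG$ be the group scheme of automorphisms of $A_h$, and let $\sfG_0 \subset \Aut(A_0)$ be the stabilizer of the class of $\sum y_i\,dx_i$ modulo exact forms. The following is proved in \cite{BK2}; see also \cite[Sections 1 and 2]{BV}.
\begin{enumerate}
\item[(Q1)] A quantization determines a class $[\eta] \in H^0(U,\Omega^1/d\O)$ with $d\eta=\omega$.
\item[(Q2)] Such a class determines a $\sfG_0$-torsor on $U'$ (the Darboux lemma). Quantizations with class $[\eta]$ are the twisted forms of $A_h$ given by lifts of this torsor to $\sfG$. In particular they are locally free of rank $p^{2n}$ over $\O_{U'}[[h]]$, and Azumaya after inverting $h$.
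\item[(Q3)] The map $\sfG \to \sfG_0$ is surjective, and its kernel is the group $A_h^\times/k[[h]]^\times$ of inner automorphisms.
\end{enumerate}

\begin{Proposition}\label{prop:even}
Let $\eta$ be a $1$-form on $U$ with $d\eta=\omega$. An even quantization with class $[\eta]$ exists if $H^2(U',F_*\O/\O)=0$. It is unique up to isomorphism if $H^1(U',F_*\O/\O)=0$. The same holds in the following two settings:
\begin{enumerate}
\item for a family of such pairs $(U,\eta)$ over a line, using the relative Frobenius;
\item equivariantly, for a torus which scales $\eta$ and $h$ by a character $\chi$. Here only the weight spaces of the multiples of $\chi$ have to vanish.
\end{enumerate}
\end{Proposition}
\begin{proof}
The basic case is in \cite{BK2,BV}. We recall the argument in a form which covers (1) and (2).

Let $\tau$ be the anti-involution of $A_h$ fixing the $x_i$ and $y_i$. It acts on $\sfG$ by conjugation, and trivially on $\sfG_0$. The kernel in (Q3) is filtered, with first quotient $A_0^\times/\Gm$ and further quotients $A_0/\mathbb{G}_a$. These are commutative and killed by $p$, so $\bZ/2$ has no higher cohomology with coefficients in them.

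It follows that the fixed subgroup $\sfG^\tau$ surjects onto $\sfG_0$, and that even quantizations correspond to lifts of the torsor to $\sfG^\tau$. Since $\tau$ acts on $A_0^\times/\Gm$ by inversion, the kernel of $\sfG^\tau \to \sfG_0$ has only quotients of the form $A_0/\mathbb{G}_a$. The twist of $A_0/\mathbb{G}_a$ by the torsor is $F_*\O/\O$. The claim now follows by lifting one step at a time.

For (1) we only need the $\sfG_0$-torsor to exist in families. By the Darboux lemma at a point, $\Aut(A_0)$ acts transitively on the smooth variety of nondegenerate classes in $\Omega^1_{A_0}/dA_0$. So the orbit map is faithfully flat, which is what is needed.

For (2), give $y_i$ and $h$ weight $\chi$ and $x_i$ weight zero. Then the torsor and all the extensions above are equivariant. The obstructions lie in equivariant cohomology, which is a weight space.
\end{proof}

\section{Structure results}\label{sec:structure}

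In Sections \ref{sec:structure}--\ref{sec:gluing} we fix a projective variety $Y$ of dimension $2n$ with symplectic singularities, and a finite set $\sZ$ of crepant models containing $Y$. Choose a $\Q$-factorial terminalization of each member of $\sZ$. Denote these by $X_a$ and their smooth loci by $U_a$. We abbreviate $X=X_1$ and $U=U_1$. Fix a line bundle $L$ on $X$ which is ample over $Y$ and whose strict transform is Cartier on every $X_a$.

Let $Y_0 \subset Y$ be the open set over which all the $X_a$ coincide, and let $X^\circ$ be the smooth locus of its preimage. At a point of codimension two in $Y$, each $X_a$ is the minimal resolution. So by (S4) the complement of $X^\circ$ has codimension at least two in every $X_a$.

\subsection{Conical charts}

A \emph{chart} is an affine scheme $V$, \'etale over $Y$ and over a cone $C$, such that the $X_a$, the members of $\sZ$, the morphisms between them and the line bundles $L$ are pulled back over $V$ from $\Gm$-equivariant objects over $C$. We write $C_a$, $C_0$ and $C^\circ$ for the counterparts of $X_a$, $Y_0$ and $X^\circ$. No compatibility of symplectic forms is required.

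\begin{Lemma}\label{lem:charts}
The variety $Y$ is covered by finitely many charts. We may assume that each $C_a$ has an equivariant ample line bundle $N_a$ whose strict transform is Cartier on $C_1$.
\end{Lemma}
\begin{proof}
By (S5), the henselization $R$ of $Y$ at a point is that of a cone $C$ at its vertex. Choose an equivariant $\Q$-factorial terminalization $\widetilde C \to C$. We claim that $\Cl(\widetilde C) \to \Cl(\widetilde C_R)$ is surjective.

The normalization of an exceptional prime divisor is equivariant and projective over $C$. Its ring of functions is therefore a graded domain with degree zero part $\C$, so its fiber over the vertex is connected. Hence the divisor stays irreducible over $R$.

It remains to see that $\Cl(C)$ surjects onto $\Cl(\hR) \supset \Cl(R)$ (cf.\ \cite{Fl}). Extend a given class to a line bundle $D$ on the base change to $\hR$ of the smooth locus of $\widetilde C$. There $H^1(\O)=0$ by \eqref{eq:depth}, so the Euler vector field lifts to a first order differential operator on $D$. The semisimple parts of this operator on the quotients $\Gamma(D)/\m^i\Gamma(D)$ are compatible gradings. So $\Gamma(D)$ is the completion of a finitely generated graded $\C[C]$-module. This proves the claim.

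Over $R$, each $X_a$ is isomorphic to $\widetilde C$ in codimension one. So each of our models is the $\Proj$ of the section ring of a divisor on $\widetilde C_R$. By the claim this divisor comes from $\widetilde C$, where its section ring is finitely generated \cite{BCHM} and graded. This defines the models of $C$.

Since $X$ is $\Q$-factorial, we can choose the divisors for the $X_a$ to be Cartier on $X$. All the required properties hold near the fibers over the vertex. They hold everywhere because $\Gm$ contracts $C$ to the vertex.
\end{proof}

\begin{Lemma}\label{lem:torsion}
For all sufficiently large primes $p$, every line bundle of $p$-power order on $U_V$, where $V$ is \'etale over $Y$, is trivial \'etale locally on $V$.
\end{Lemma}
\begin{proof}
Let $g\colon U \to Y$ be the projection. By the Kummer sequence and the comparison theorem, it suffices to show that $R^1g_*(\bZ/p)=0$ in the analytic topology.

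We have $R^1g_*\O=0$, by rationality and the analytic version of \eqref{eq:depth}. We also have $g_*\O=\O_Y$. So the exponential sequence gives $R^1g_*\bZ=0$. Hence $R^1g_*(\bZ/p)$ is the $p$-torsion of $R^2g_*\bZ$. This sheaf is constructible, so it has no $p$-torsion for large $p$.
\end{proof}

\subsection{Twistor families}

Fix a chart, with form $\omega$ of weight $w$. The deformation of $C_1$ below is the twistor deformation of \cite{Ka2,Na2}. We recall its construction, and then show that it deforms all the $C_a$ at once.

\begin{Proposition}\label{prop:twistor}
There are a graded affine variety $\sC$, a flat function $t$ of weight $w$ on $\sC$ with zero fiber $C$, and equivariant projective morphisms $\sC_a \to \sC$, with the following properties.
\begin{enumerate}
\item Each $\sC_a$ has rational Gorenstein singularities and zero fiber $C_a$. The map $\sC_a \to \sC$ is an isomorphism over $t \neq 0$.
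\item The smooth locus $\sU_a \subset \sC_a$ of $t$ has complement of codimension at least $4$. The $\sU_a$ have a common open subset $\sU^\circ$, with zero fiber $C^\circ$, whose complement has codimension at least $3$.
\item The bundle $L$ extends to an equivariant line bundle $\sL$ on each $\sU_a$. The associated $\Gm$-torsor $M_a \to \sU_a$ has a symplectic form $\Omega$ of weight $w$. This form is invariant under the fiberwise action, has moment map $t$, and reduces to $\omega$ at $t=0$. These data agree over $\sU^\circ$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We start with $a=1$. Cover the smooth locus of $C_1$ by invariant affine open sets. Over each, choose a homogeneous connection $\theta_i$ on the $\Gm$-torsor $P_i$ of $L$. The form $\omega + d(t\theta_i)$ on $P_i \times \Spf \C[[t]]$ is symplectic with moment map $t$.

Moser's argument identifies these forms on overlaps, by equivariant isomorphisms which preserve $t$ and are the identity modulo $t$. Ignoring weights, the automorphisms of this kind form a pro-unipotent sheaf of groups whose Lie algebra consists of the Hamiltonians in $t^2\O[[t]]$. On the smooth locus of $C_1$ we have $H^2(\O)=0$ by \eqref{eq:depth}. So the isomorphisms can be corrected to a homogeneous cocycle.

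Dividing by the fiberwise action gives a graded formal deformation of the smooth locus, with a line bundle. By \eqref{eq:depth} its direct image is a flat formal deformation of $(C_1,L)$. We have $H^1(C_1,L^i)=0$ for $i \ge 0$ by Kawamata--Viehweg vanishing. So taking $\Proj$ of the homogeneous sections algebraizes the deformation to $\sC_1$. Put $\sC=\Spec \Gamma(\sC_1,\O)$.

The form $\Omega$ is algebraic as well. Indeed, $H^0$ and $H^1$ of a graded vector bundle on $\sU_1$ are finitely generated by Grothendieck's finiteness theorem, so their weights are bounded below. Hence homogeneous formal sections are algebraic. The statements about singularities and nondegeneracy hold along $t=0$, and spread by the contracting action.

Let $\eta$ be the contraction of $\Omega/w$ with the Euler vector field. Then $d\eta=\Omega$, and the value of $\eta$ on the generator of the fiberwise action is $\pm t$. So on a fiber with $t \ne 0$, the form $\pm\eta/t$ is a connection on $\sL$ over the smooth locus. The local connection forms extend to a resolution of the fiber \cite{GKKP}. Hence $\sL$ has degree zero on every complete curve in the fiber. As $\sL$ is ample there are no such curves, and $\sC_1 \to \sC$ is an isomorphism over $t \neq 0$. In particular it is small.

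Now take any $a$. Since $\O_{C_1}$ is acyclic, $N_a$ extends to an equivariant line bundle on $\sC_1$. The pair $(\sC,C)$ is plt by inversion of adjunction \cite[Theorem 5.50]{KM}. So the section ring of this bundle is finitely generated \cite{BCHM}. Let $\sC_a$ be its $\Proj$, which is small over $\sC$.

Over $\sC \setminus (C \setminus C_0)$ the bundle is already relatively ample on $\sC_1$, so there $\sC_a=\sC_1$. We take $\sU^\circ$ to be the smooth locus of $t$ in this common open set.

The zero fiber $C_a^*$ of $\sC_a$ is normal, because $(\sC_a,C_a^*)$ is plt. It is crepant over $C$ by adjunction. So each of its divisors appears on $C_1$. Conversely $C_a^*$ contains $C^\circ$, and hence contains the generic point of each divisor of $C_1$. Thus $C_a^*$ and $C_a$ are isomorphic in codimension one. The divisor $N_a$ is ample on both, so $C_a^*=C_a$.

The codimension bounds follow. Finally, $\sL$ and $\Omega$ extend from $\sU^\circ$ to the smooth variety $\sU_a$.
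\end{proof}

\section{Orders in characteristic $p$}\label{sec:charp}

\subsection{Reduction}

Spread out the data of Section \ref{sec:structure} over a finitely generated ring $S \subset \C$ which is smooth over $\bZ$. We shrink $\Spec S$ whenever necessary. For a closed point of $\Spec S$, let $k$ be an algebraic closure of its residue field and $p$ its characteristic. In this section all varieties are reduced to $k$.

We may assume that $p>2n+2$, that $p$ does not divide the weights $w$, and that Lemma \ref{lem:torsion} holds. We may also assume that normality, the CM property, the codimension bounds and the vanishing of higher direct images of structure sheaves are preserved.

For large $p$, rational Gorenstein singularities reduce to strongly $F$-regular ones \cite{Ha,MS}. So on $T=C_a$, $\sC_a$ or $X_{a,V}$ with $V$ affine, the map $\O_{T'} \to F_*\O_T$ splits locally. Hence $F_*\O/\O$ is CM and acyclic. By \eqref{eq:depth},
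\begin{equation}\label{eq:B1}
H^1(F_*\O/\O)=H^2(F_*\O/\O)=0 \ \text{ on the smooth loci,}
\end{equation}
and $H^1(F_*\O/\O)=0$ on $\sU^\circ$. Here the smooth locus of $\sC_a$ means $\sU_a$.

\subsection{Graded quantizations}

Let $T$ be a terminal model of a cone. By \eqref{eq:depth}, the direct image of a quantization of its smooth locus is a flat formal deformation $\O_h$ of $F_*\O_T$. We call it a quantization of $T$.

Suppose $\O_h$ is graded, with $h$ of weight $w$. By taking homogeneous sections, it is the completion of a graded coherent algebra on $T' \times \bA^1$. We denote this algebra by the same letter, and treat modules in the same way. Since $T$ is projective over a cone,
\begin{equation}\label{eq:flow}
\text{every nonempty closed invariant subset of } T' \times \bA^1 \text{ meets } h=0.
\end{equation}

As $H^1(T,\O)=H^2(T,\O)=0$, each equivariant line bundle $N$ deforms uniquely to a graded right $\O_h$-module $N_h$ which is locally free of rank one. The same remarks apply to graded deformations of $F_*\O_{\sC_a}$.

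Given an equivariant line bundle $L$ and an integer $c$, put
$$\O_c = \sEnd_{\O_h}(L^c_h), \qquad \sA_c = \O_c|_{h=1}, \qquad \sM_c = L^c_h|_{h=1}.$$

\begin{Lemma}\label{lem:graded}
The fibers of $\O_c$ over $h \neq 0$ are rigid orders on $T'$. They have no higher direct images under the morphisms from $T$ to the other models in the chart. The module $\sM_c$ is locally free of rank one over $\sA_0$, and on the smooth locus
$$\det \sM_c \cong (L')^{cp^{2n-1}}.$$
\end{Lemma}
\begin{proof}
The sheaves $\O_c$ and $\O_c/\O_{T' \times \bA^1}$ are flat over $k[h]$, and reduce to $F_*\O$ and $F_*\O/\O$. So the CM property, the vanishing statements and the local freeness of $\sM_c$ hold along $h=0$. By \eqref{eq:flow} they hold everywhere.

Over the smooth locus, the non-Azumaya locus of $\O_c$ is an invariant divisor. By (Q2), near $h=0$ it is supported on $h=0$. The closure of another component would meet $T' \times 0$ in a divisor, by \eqref{eq:flow}, and so would meet the smooth locus. Hence there is no other component.

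The Picard group of a smooth variety is homotopy invariant. So $\det\sM_c$ is isomorphic to $\det F_*L^c$, which is the norm of $L^c$ tensored with $\det F_*\O$. The norm of $L$ is $(L')^{p^{2n-1}}$. The bundle $\det F_*\O \cong \det\sA_0$ is trivial, since $\sA_0$ is Azumaya.
\end{proof}

\subsection{Quantizing the twistor family}

Fix a chart.

\begin{Proposition}\label{prop:B}
For each $a$ there is a graded $\O_{\sC_a'}[h]$-algebra $\sB^a$, which is a flat deformation of $F_*\O_{\sC_a}$, with a homogeneous central lift $\hat t$ of $t$, such that
\begin{enumerate}
\item $\hat t^{\,p} - h^{p-1}\hat t = t'$,
\item $\sB^a/\hat t$ is a graded even quantization of $C_a$, and for $0 \le c < p$ the associated algebra $\O_c$ is $\sB^a/(\hat t - ch)$,
\item the pairs $(\sB^a,\hat t)$ are all isomorphic over $\sU^\circ$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The torus $\Gm^2$ acts on $M_a$, and scales the primitive $\eta$ of $\Omega$ by a character which is trivial on the fiberwise action. The fiberwise invariant part of $F_*\O/\O$ on $M_a$ is $F_*\O/\O$ on $\sU_a$. By Proposition \ref{prop:even} and \eqref{eq:B1}, $M_a$ has an equivariant even quantization $\O_h$, and these are all isomorphic over $\sU^\circ$.

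Let $\sB_i$ be the part of $\O_h$ of fiberwise weight $i$. It deforms $\sL^i$. Let $\partial$ be the derivation which acts on $\sB_i$ by $i$. It is linear over the center. We choose the sign of $t$ so that $\partial$ reduces to $\{t,-\}$.

Derivations of an Azumaya algebra are locally inner. So locally $h\partial=\ad f$ with $f \in \O_h[h^{-1}]$. If $f$ has a pole, its leading coefficient is Poisson central. It is therefore a $p$-th power and can be removed by subtracting a central element. In the same way we arrange $f \equiv t$ modulo $h$. Taking the invariant part, we may assume $f \in \sB_0$.

These local solutions form a torsor under $h\O_{\sU_a'}[[h]]$, which has no $H^1$. So there is a global solution. Let $\hat t$ be the $\tau$-invariant part of its component of weight $w$. This is again a solution.

Two homogeneous $\tau$-invariant solutions differ by $h^2$ times a global central element of negative weight. So $\hat t$ is unique, also over $\sU^\circ$. We define $\sB^a$ to be the direct image of $\sB_0$ on $\sC_a$. This proves (3).

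Since $\partial^p=\partial$, the element $\hat t^{\,p}-h^{p-1}\hat t-t'$ is central. It is $\tau$-invariant, has weight $pw$, and is divisible by $h^{p-1}$. The weights of global functions on $\sU_a'$ are nonnegative multiples of $p$, and $p \nmid w$. So this element is a scalar multiple of $h^p$, and it vanishes because $p$ is odd. This proves (1).

By (1), the central subalgebra $\O_{\sU'_a}$ acts on $\sB_0/\hat t$ through its quotient by $t'$. The congruence for $p$-th powers and the anti-involution pass to the quotient. So $\sB_0/\hat t$ is an even quantization of the smooth locus of $C_a$.

The right module $\sB_c/\sB_c\hat t$ deforms $L^c$, and $\hat t$ acts on it from the left by $ch$. The resulting map from $\sB_0/(\hat t-ch)$ to its endomorphism algebra is an isomorphism modulo $h$, hence an isomorphism. This proves (2).
\end{proof}

We write $\sA_c^a$ for the resulting rigid order on $C_a'$.

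\subsection{Generation}

Fix an ultrafilter on the set of closed points of $\Spec S$ which contains all nonempty open sets. The phrase ``almost all'' refers to this ultrafilter. The ultraproduct $K$ of the fields $k$ is algebraically closed of characteristic zero, and contains $S$.

Given a graded vector space $E$ for each closed point, let $E^*$ be the direct sum over all weights of the ultraproducts of the weight spaces. This operation is exact. If the $E$ are cohomology groups of a graded coherent sheaf on $\sC_a$ defined over $S$, then $E^*$ is the corresponding group over $K$, by generic base change.

\begin{Lemma}\label{lem:bfunction}
Let $\sN$ be an equivariant line bundle on $\sC_a$, defined over $S$, and $N$ its restriction to $C_a$. There is an integer $\nu$ with the following property. At almost all points, and for all but at most $\nu$ values of $c$, the $\sA^a_c$-module $N_h|_{h=1}$ is a direct summand of a free module of finite rank.
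\end{Lemma}
\begin{proof}
Let $\sN_h$ be the deformation of $\sN$ to a $\sB^a$-module, and put
$$B=\Gamma(\sEnd(\sN_h)), \qquad P=\Gamma(\sN_h), \qquad P^\vee=\Gamma(\sN_h^\vee).$$
Since $\O_{\sC_a}$ is acyclic, $B^*/h=K[\sC]$. In particular $B^*$ is Noetherian.

Consider $H=H^1(\sN_h)^*$. We have $H/h \subset H^1(\sN_K)$. The same inclusion at each closed point shows that the weights of $H$ are bounded below. So $H$ is a finitely generated $B^*$-module.

The group $H^1(\sN_K)$ is killed by a power of $t$, by Proposition \ref{prop:twistor}(1). The $h$-torsion submodule $H_{tors}$ is killed by a power of $h$, and $H_{tors}/h \subset H/h$. Hence $\hat t$ is nilpotent on $H_{tors}$.

The cokernel of $P^* \to \Gamma(\sN_K)$ embeds in $H_{tors}$, so it is killed by a power of $t$. The same argument applies to $P^\vee$. Moreover $\Gamma(\sN_K) \cdot \Gamma(\sN_K^{-1})$ contains a power of $t$, again by Proposition \ref{prop:twistor}(1). Therefore the image in $K[\sC]$ of the two-sided ideal $I=P^* \cdot (P^\vee)^* \subset B^*$ contains a power of $t$.

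Let $Q=B^*/(I,h-1)$. This is a filtered algebra, and $\gr Q$ is a Poisson quotient of $K[\sC]/t^i$ for some $i$. Its Poisson primes are Poisson primes of $K[C]$. By (S3) and Lemma \ref{lem:center}, the center of $Q$ is finite dimensional. So $b(\hat t)=0$ in $Q$ for some monic polynomial $b$. Let $\nu$ be its degree.

This relation is a finite identity among homogeneous elements. So at almost all points there is a monic $b \in k[\hat t]$ of degree $\nu$ which lies in $P \cdot P^\vee$ modulo $h-1$. If $b(c) \neq 0$, setting $\hat t=c$ shows that the identity of $N_h|_{h=1}$ factors through a free module.
\end{proof}

\begin{Proposition}\label{prop:generation}
At almost all points there is a $c$, with $0 \le c<p$, such that $\sA_c^a$ generates for every chart and every $a$.
\end{Proposition}
\begin{proof}
Fix a chart, an index $a$ and a very ample equivariant line bundle $\sN$ on $\sC_a$. Let $N$ be its restriction to $C_a$.

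Put $\mathcal{K}_0=\O_{C_a}$. Inductively choose exact sequences of graded bundles over $S$,
$$0 \to \mathcal{K}_i \to \sV_i \to \mathcal{K}_{i-1} \to 0 \qquad (1 \le i \le 2n+1),$$
in which $\sV_i$ is a sum of shifts of $N^{-m_i}$, with $m_i>0$ so large that $H^1(\mathcal{K}_{i-1} \otimes N^{m_i})=0$. We may assume that this vanishing persists in characteristic $p$.

Tensor these sequences with $N^l$, for any integer $l$. By the vanishing, they lift one after another to exact sequences of graded locally projective $\O_c$-modules. At $h=1$ we obtain an extension class in $\Ext^{2n+1}$ between locally projective modules, and this group vanishes because $\dim C_a = 2n$. So $N^l_h|_{h=1}$ is a direct summand, in the derived category, of a bounded complex whose terms are sums of the modules $N_h^{l-m_i}|_{h=1}$.

By Lemma \ref{lem:bfunction}, for all but boundedly many $c$ the modules $N_h^l|_{h=1}$ with $-\max m_i \le l<0$ lie in the thick subcategory generated by $\sA_c^a$. By induction, so do those with $l \ge 0$.

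The uniqueness of deformations gives $N_h^{pl}|_{h=1} \cong \sA_c^a \otimes (N')^l$. These modules, for $l \ge 0$, generate the derived category because $N'$ is very ample. Hence $\sA_c^a$ generates.

There are finitely many charts and indices, and $p$ tends to infinity along the ultrafilter. So one value of $c$ works for all of them.
\end{proof}

\subsection{Independence of the chart}

Let $V=\Spec R$. Consider either $T=X_V$ with $V$ \'etale over $Y$, or $T=V$ with $V$ \'etale over some $X_a$. In this subsection $U$ denotes the smooth locus of $T$.

Suppose that for $i=0,1$ we have an \'etale map $T \to T_i$ to a terminal model of a cone. In the case $T = X_V$ we assume that it is the base change of an \'etale map from $V$ to that cone. Suppose also that $T_i$ has a graded even quantization, and an equivariant line bundle which pulls back to $L$. By Lemma \ref{lem:graded} we obtain two rigid orders $\sA_c^{(0)}$ and $\sA_c^{(1)}$ on $T'$.

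\begin{Proposition}\label{prop:indep}
The orders $\sA_c^{(0)}$ and $\sA_c^{(1)}$ are isomorphic \'etale locally on $V'$. Moreover, $\sA_0^{(0)}$ is \'etale locally isomorphic to its opposite.
\end{Proposition}
\begin{proof}
Fix a closed point $y$. By Lemma \ref{lem:constant}(2) with $B=k[h^{\pm1}]$, all the fibers of $\O_c^{(i)}$ over $h \neq 0$, including the generic one, are equivalent. The anti-involution identifies the opposite of the fiber of $\O_0^{(0)}$ at $h=1$ with its fiber at $h=-1$. This gives the second claim.

The two quantizations pull back to even quantizations of $U$, possibly for different symplectic forms. Since $d\O \cong F_*\O/\O$, the vanishing \eqref{eq:B1} shows that their classes in (Q1) are represented by global $1$-forms $\eta_0$ and $\eta_1$. Put
$$\eta_s=(1-s)\eta_0+s\eta_1.$$
Then $(d\eta_s)^n=f \cdot (d\eta_0)^n$ for some $f \in \Gamma(U,\O)[s]=R[s]$. The function $f$ is a unit at $s=0$ and at $s=1$.

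Over $R^\sharp=R[s,f^{-1}]$ the family $d\eta_s$ is symplectic. By Proposition \ref{prop:even}(1) it has an even quantization. By uniqueness, its restrictions to $s=0$ and $s=1$ are the two given ones.

Take the direct image to $T_{R^\sharp}$, deform $L^c$, and form the endomorphism algebra. By Grothendieck's existence theorem we obtain a coherent algebra $\sA$ over the Frobenius twist of $R^\sharp$ with $h$ adjoined formally. It is CM, hence locally free over $U'$. At $s=i$ it is the base change of $\O_c^{(i)}$.

Let $\bar f \in k[s]$ be the value at $y$ of the twist of $f$, and let $B=k[s,\bar f^{-1}]((h))$. This is a Dedekind domain, and $\sA$ pulls back to $\hR'_B$. The fibers at the closed points $s=0$ and $s=1$ are the rigid orders $\O_c^{(i)} \otimes k((h))$. By Lemma \ref{lem:constant}(2) both are equivalent to the generic fiber. So $\sA_c^{(0)}$ and $\sA_c^{(1)}$ are equivalent at $y$, and Lemma \ref{lem:constant}(1) applies.
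\end{proof}

\section{Lifting and gluing}\label{sec:gluing}

Fix a closed point of $\Spec S$ and an integer $c$ as in Proposition \ref{prop:generation}. Our orders live on Frobenius twists. These are the reductions of the original varieties along the composite of $S \to k$ with the Frobenius of $k$. From now on we use this composite and drop the primes.

Let $W$ be the ring of Witt vectors of $k$. Lift $S \to k$ to an injective map $S \to W$, by sending \'etale coordinates to algebraically independent elements. Choose an embedding $\Frac W \subset \C$ extending $S \subset \C$. We thus have models $Y_W$, $X_{a,W}$ of our complex varieties.

For a closed point $y \in Y_W$, let $R_y$ be the henselian local ring and $\hR_y$ its completion. Choose a chart containing $y$. By Lemma \ref{lem:lift} with $u=p$, each $\sA_c^a$ has a unique lift $\widehat\sA^a$ over $\hR_y$. It is rigid, it generates, and it has no higher direct images on the members of $\sZ$.

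\subsection{Gluing the lifts}

Let $\sF$ be the \'etale sheaf of sets on $Y_W$ associated to the following presheaf. To $V$ it assigns the isomorphism classes of coherent algebras on $X_V$ which are Azumaya on $U_V$.

\begin{Proposition}\label{prop:glue}
There is a global section $\sA$ of $\sF$ whose base change to $\hR_y$ is $\widehat\sA^1$ for every closed point $y$.
\end{Proposition}
\begin{proof}
By Proposition \ref{prop:indep}, the orders $\sA_c^1$ of the various charts are locally isomorphic on overlaps.

Consider algebras which are Azumaya on $U$, together with an isomorphism of their reduction modulo $p$ with $\sA_c^1$. This is a functor of finite presentation, and it has a point over $\hR_y$. By Artin approximation it has a point over an \'etale neighborhood of $y$.

By Lemma \ref{lem:lift}, any two such algebras are isomorphic over the completion at each closed point of the special fiber. By Artin approximation they are then isomorphic over the henselization. So these local sections glue to a section of the restriction of $\sF$ to $Y_k$.

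Since $Y_W$ is proper over the henselian ring $W$, proper base change for sheaves of sets gives $H^0(Y_W,\sF)=H^0(Y_k,\sF|_{Y_k})$ \cite[XII, Th\'eor\`eme 5.1]{SGA4}.
\end{proof}

\subsection{Passing to the other models}

\begin{Proposition}\label{prop:transfer}
For every $a$ and $y$, the algebras $\widehat\sA^a$ and $\widehat\sA^1$ are isomorphic over $X^\circ$.
\end{Proposition}
\begin{proof}
Let $\widetilde R$ be the complete local ring of $\sC_W$ at the image of $y$, so that $\widetilde R/t=\hR_y$. Set $h=1$ in $\sB^a$ and change base to $\widetilde R/p$. By Proposition \ref{prop:B}(1) the result is a product of $p$ algebras, indexed by the value of $\hat t$ in $\mathbb{F}_p$.

The factor indexed by $c$ is a lift of $\sA_c^a$ with respect to $u=t$. So it is a rigid order, by Lemma \ref{lem:lift}. Let $\widetilde\sA^a$ be its lift to $\widetilde R$ with respect to $u=p$. By the uniqueness of lifts, $\widetilde\sA^a/t \cong \widehat\sA^a$.

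By Proposition \ref{prop:B}(3), the algebras $\widetilde\sA^a$ and $\widetilde\sA^1$ are isomorphic modulo $p$ over $\sU^\circ$. The complement of $\sU^\circ$ has codimension at least three. So by \eqref{eq:depth} the quotient of $\widetilde\sA^1/p$ by $\O$ has no $H^1$ on $\sU^\circ$, and the isomorphism lifts compatibly modulo all powers of $p$.

By \eqref{eq:depth} and the theorem on formal functions,
$$\Gamma(\widetilde\sA^a)=\varprojlim\, \Gamma(\sU^\circ,\widetilde\sA^a/p^i).$$
Hence $\Gamma(\widetilde\sA^a) \cong \Gamma(\widetilde\sA^1)$ as $\widetilde R$-algebras.

The maps $\sC_a \to \sC$ are small. So $\widetilde\sA^a$ and $\widetilde\sA^1$ are isomorphic on $\sU^\circ$ away from a subset of codimension two. Both are locally free there, so they are isomorphic on all of $\sU^\circ$. Now restrict to $t=0$.
\end{proof}

\subsection{Splitting}

Put $r=p^n$. This is the degree of our Azumaya algebras. Their Brauer classes are studied in general in \cite{KT,BV}. Here the anti-involution gives a short argument.

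\begin{Proposition}\label{prop:split}
\'Etale locally on $Y_W$, there is a vector bundle $\sE$ on $U$ with
\begin{equation}\label{eq:normal}
\sEnd(\sE) \cong \sA|_U \qquad \text{and} \qquad (\det\sE)^r \cong L^{cp^{2n-1}}.
\end{equation}
Over $\C$, any two such bundles are isomorphic \'etale locally on $Y$.
\end{Proposition}
\begin{proof}
Work first over $\hR_y$, and let $\widehat\sA_0$ be the lift of $\sA_0^1$. By Proposition \ref{prop:indep} and the uniqueness of lifts, it is isomorphic to its opposite. So its class in the flat cohomology group $H^2(U,\mu_r)$ is killed by $2$, as well as by the odd number $r$. Hence the class is zero, and $\widehat\sA_0|_U \cong \sEnd(\sE_0)$ for a bundle $\sE_0$ with trivial determinant.

The algebra $\sEnd(\sM_c)=\sA_c^1$ is acyclic. So $\sM_c$ lifts to a locally free $\widehat\sA_0$-module $\widehat\sM$ of rank one. Its endomorphism algebra is a lift of $\sA_c^1$, and therefore is $\widehat\sA^1$. On $U$ we can write $\widehat\sM=\sE \otimes \sE_0^\vee$. Then $\sEnd(\sE) \cong \widehat\sA^1|_U$ and $\det\widehat\sM=(\det\sE)^r$.

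Locally on $X$ the module $\widehat\sM$ is isomorphic to $\widehat\sA_0$, whose determinant is trivial. So $\det\widehat\sM$ extends to a line bundle on $X_{\hR_y}$. Such a line bundle is determined by its reduction modulo $p$, because $\O$ is acyclic. Lemma \ref{lem:graded} now gives \eqref{eq:normal} over $\hR_y$.

By Artin approximation, \eqref{eq:normal} has a solution over an \'etale neighborhood of each closed point. These neighborhoods cover $Y_W$, since it is proper over $W$.

Two solutions differ by a line bundle $D$ on $U$ with $D^{r^2}$ trivial. Over $\C$ such a $D$ is locally trivial by Lemma \ref{lem:torsion}.
\end{proof}

\section{Induced t-structures}

\subsection{Crepant models}

\begin{Theorem}\label{thm:main}
Let $Y$ be a projective variety such that $Y$ or $Y \times \P^1$ has symplectic singularities. Let $\sZ$ be a finite set of crepant models of $Y$ which contains $Y$. Then the members of $\sZ$ have enhancements $\sE$ with the following property. For every morphism $\rho\colon Z \to Z^+$ over $Y$ between members of $\sZ$, the enhancements are compatible and
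$$R\rho_*\colon D(Z,\sE) \longrightarrow D(Z^+,\sE)$$
is an equivalence.

If a connected linear algebraic group $H$ acts compatibly on the members of $\sZ$, then the enhancements can be chosen to be invariant under every element of $H$.
\end{Theorem}
\begin{proof}
Suppose first that $Y$ has symplectic singularities. Let $\sA^a$ be the direct image of $\sA|_{X^\circ}$ on $X_a$. It is defined \'etale locally on $Y_W$. By Proposition \ref{prop:transfer} and \eqref{eq:depth}, its base change to $\hR_y$ is $\widehat\sA^a$.

So over $\hR_y$ the algebra $\sA^a$ is a rigid order which generates and has no higher direct images on the members of $\sZ$. These properties descend to $R_y$ by faithful flatness. Every point of $Y_W$ specializes to a closed point, so they hold over all affine \'etale open sets on which $\sA$ is defined. We now change base to $\C$.

Proposition \ref{prop:split} gives bundles $\sE_i$ on $X^\circ$, over the members of an \'etale cover of $Y$, which are locally isomorphic on overlaps. Let $Z \in \sZ$ and let $\rho_a\colon X_a \to Z$ be one of our terminalizations. The map $\rho_a$ is an isomorphism over the smooth locus of $Z$. So $\sE_i$ is defined on a big open subset of $Z$, and we extend it reflexively.

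The trace form identifies the CM sheaf $\sA^a$ with its dual. Since $\rho_a$ is crepant, Grothendieck duality gives
$$R\sHom(\rho_{a*}\sA^a,\O_Z) \cong R\rho_{a*}\sA^a=\rho_{a*}\sA^a.$$
So $\rho_{a*}\sA^a$ is CM, and hence equals $\sEnd(\sE_i)$ on $Z$. This algebra is Azumaya on the smooth locus, so $\sE_i$ is locally free there. We have therefore constructed enhancements, and they are compatible.

The algebra $\rho_{a*}\sA^a$ is acyclic over affine open sets of $Y$. It also generates. Indeed $R\rho_{a*}L\rho_a^*$ is the identity by the projection formula. So if $R\Gamma(\mathcal{G})=0$ then $R\Gamma(L\rho_a^*\mathcal{G})=0$, which gives $L\rho_a^*\mathcal{G}=0$ and $\mathcal{G}=0$.

By Lemma \ref{lem:tilting}, the functor $D(Z,\sE) \to D(Y,\sE)$ is an equivalence locally on $Y$. By Section \ref{sec:enh} it is an equivalence. The claim for a general $\rho$ follows from the claims for $Z$ and $Z^+$.

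For the invariance, choose the $X_a$ to be $H$-equivariant and $L$ to be linearized. Along a smooth curve in $H$, the translates of $\sA$ form, \'etale locally, a family of rigid orders near any given $y$. By Lemma \ref{lem:constant} their isomorphism class is locally constant. As $H$ is connected, $\sA$ is invariant. Then so is $\sE$, by the uniqueness in Proposition \ref{prop:split}.

Finally, if $Y \times \P^1$ has symplectic singularities, we apply the construction to the models $X_a \times \P^1$ and restrict to a point of $\P^1$. The algebras $\sA^a$ are CM, hence flat over $\P^1$. So all the properties used above are preserved.
\end{proof}

We define the \emph{exotic t-structure} on $D(Z,\sE)$ by transporting the standard t-structure from $D(Y,\sE)$. It is bounded and local over $Y$, and its heart is the category of coherent modules over the enhancement of $Y$. All the functors $R\rho_*$ in the theorem are t-exact for these t-structures.

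\subsection{Sequences of flops}

The construction applies in particular when $Y$ is itself $\Q$-factorial and terminal, with $\sZ=\{Y\}$ and $L=\O$. It then depends only on the chosen $W$-point of $\Spec S$. We denote the result by $\sE^Y$.

\begin{Lemma}\label{lem:local}
Carry out the construction for $Y$ and for its terminalization $X_a$, using the same $W$-point. Then the enhancement $\sE$ of $X_a$ obtained from $Y$ is $\sE^{X_a}$.
\end{Lemma}
\begin{proof}
Let $x$ be a closed point of $X_{a,W}$. The module $\sM_c$ is locally free, so $\sA_c^a \cong \sA_0^a$ near $x$ in characteristic $p$. By the case $T=V$ of Proposition \ref{prop:indep}, this order is \'etale locally isomorphic to the one which defines $\sE^{X_a}$.

By Lemma \ref{lem:lift} and Artin approximation, their lifts are isomorphic on an \'etale neighborhood of $x$. These neighborhoods cover $X_{a,W}$.

So over $\C$ we have, locally on $X_a$, an isomorphism $\sE \cong \sE^{X_a} \otimes D$ on the smooth locus for some line bundle $D$. Since $L$ is Cartier on $X_a$, the normalization \eqref{eq:normal} shows that $D^{r^2}$ is locally trivial. Then $D$ is locally trivial, by Lemma \ref{lem:torsion} for $X_a$.
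\end{proof}

\begin{Theorem}\label{thm:flops}
Let $X$ and $X^+$ be birational projective symplectic varieties with $\Q$-factorial terminal singularities. Then there are enhancements of the form $\sE^X$ and $\sE^{X^+}$ such that
$$D(X,\sE^X) \cong D(X^+,\sE^{X^+}).$$
\end{Theorem}
\begin{proof}
By \cite{Kw2}, $X$ and $X^+$ are connected by a sequence of flops
$$X^{(i)} \longrightarrow Y^{(i)} \longleftarrow X^{(i+1)}$$
of projective varieties, with each $X^{(i)}$ terminal and $\Q$-factorial. All these varieties are symplectic, being isomorphic to $X$ in codimension one and crepant birational to it.

Spread out the data for all $Y^{(i)}$ and $X^{(i)}$ over one ring $S$. Proposition \ref{prop:generation} holds at almost all points, so one point serves for all of them. Theorem \ref{thm:main} gives an equivalence for each flop. By Lemma \ref{lem:local} these equivalences can be composed.
\end{proof}

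\section{Examples}

\subsection{Symplectic orbifolds}

Let $X$ be a projective symplectic variety with terminal quotient singularities. It is $\Q$-factorial, and \'etale locally of the form $\bA^{2n}/\Gamma$ with $\Gamma \subset Sp_{2n}$ finite. Let $q\colon \fX \to X$ be the smooth Deligne--Mumford stack with these charts.

\begin{Proposition}\label{prop:stack}
If $p$ is sufficiently large then $D(X,\sE^X) \cong D^b(\fX)$.
\end{Proposition}
\begin{proof}
Spread out finitely many such charts, and assume that $p$ is prime to the orders of the groups. Let $\mathbb{D}_h$ be the Weyl algebra of $\bA^{2n}$ over $k[h]$. Then $\mathbb{D}_h^\Gamma$ is a graded even quantization of $\bA^{2n}/\Gamma$. By Proposition \ref{prop:indep} we may use it to compute the order $\sA$ in characteristic $p$.

Take a closed point of the chart. After translating it to the origin and replacing $\Gamma$ by its stabilizer, the completion of the order is that of $\mathbb{D}_1^\Gamma$ at the origin. The fiber of the Azumaya algebra $\mathbb{D}_1$ there is $\End(\bW)$, for a projective representation $\bW$ of $\Gamma$ of dimension $p^n$.

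Since $p \nmid |\Gamma|$, we can linearize $\bW$ and lift it to $W$. For the same reason, the completion of $\mathbb{D}_1$ is equivariantly isomorphic to $\End(\bW) \otimes \widehat\O$.

By Lemma \ref{lem:lift} and Artin approximation, $\sA$ is isomorphic to $(\End(\bW) \otimes \O)^\Gamma$ on an \'etale neighborhood of this point in $X_W$. Such neighborhoods cover $X_W$. So over $\C$ the bundle $\sE^X$ extends locally to a vector bundle on $\fX$. This bundle is $\bW \otimes \O$, tensored with a line bundle.

We claim that $\bW$ contains every irreducible representation of $\Gamma$. Let $\chi$ be its Brauer character. As a representation, $\End(\bW)$ is isomorphic to the ring of functions on the Frobenius neighborhood of the origin. So if $g$ has eigenvalues $\zeta_i$ on $\bA^{2n}$, then
$$|\chi(g)|^2=\prod_{i=1}^{2n}(1+\zeta_i+\dots+\zeta_i^{p-1}).$$
For $g \ne 1$ at least two of the $\zeta_i$ differ from $1$, and the corresponding factors are bounded independently of $p$. So $\chi(g)=O(p^{n-1})$, while $\chi(1)=p^n$. The claim follows for large $p$.

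Hence each fiber of the extended bundle contains every irreducible representation of the stabilizer. The exact functors $q_*\sHom(\sE_i,-)$ are therefore local equivalences. They are compatible with the gluing in Section \ref{sec:enh}.
\end{proof}

Combining this with Theorem \ref{thm:flops} gives the following.

\begin{Corollary}\label{cor:orbifolds}
Let $X$ and $X^+$ be birational projective symplectic varieties with terminal quotient singularities. Then the associated smooth stacks are derived equivalent: $D^b(\fX) \cong D^b(\fX^+)$.
\end{Corollary}

\subsection{Convolution varieties}

Let $G$ be semisimple and $\lambda$ a dominant coweight. Let $\sZ$ be the finite set of varieties $\Gr^{\ul}$, where $\ul$ is a sequence of nonzero dominant coweights with sum $\lambda$.

\begin{Theorem}\label{thm:convolution}
The varieties $\Gr^{\ul} \in \sZ$ have enhancements $\sE$, invariant under $G[[z]] \rtimes \C^\times$, and bounded t-structures on the categories $D(\Gr^{\ul},\sE)$, such that
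\begin{enumerate}
\item $Rm_*\colon D(\Gr^{\ul},\sE) \to D(\Gr^\lambda,\sE)$ is an equivalence, and is t-exact for the standard t-structure on the target,
\item every partial convolution map induces a t-exact equivalence,
\item for any two sequences with sum $\lambda$, in particular for a sequence and any permutation of it, there is a t-exact equivalence which commutes with $Rm_*$.
\end{enumerate}
\end{Theorem}
\begin{proof}
The variety $\Gr^\lambda$ is locally the product of a transversal slice and an affine space. The slices have symplectic singularities \cite[Theorem 2.7]{KWWY}, and in particular have even dimension. So either $\Gr^\lambda$ or $\Gr^\lambda \times \P^1$ has symplectic singularities.

The varieties $\Gr^{\ul}$ are normal. The canonical bundle of each Schubert variety is the restriction of the critical line bundle on $\Gr$, and this bundle is multiplicative under convolution \cite[Sections 4.5 and 4.6]{BD}. So $m$ is crepant.

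The group $G[[z]] \rtimes \C^\times$ acts through a connected linear algebraic quotient. Now apply Theorem \ref{thm:main} and take the exotic t-structures.
\end{proof}

\section{Some final remarks}\label{sec:final}

Our enhancements depend on a large prime, and on non-terminal models also on $L$ and $c$. We expect the category $D(X,\sE^X)$ of a terminal variety to be independent of the prime. Proposition \ref{prop:stack} confirms this for orbifolds, but we have no proof in general.

In \cite{BM} and \cite{CKo} the ordinary direct image to the base is t-exact. In our setting the exact functor is the direct image of modules over the enhancement. The two are related if $\O$ is a local direct summand of $\sE$. We do not know whether this can always be arranged, and we do not identify our t-structures in type A with those of \cite{CKo}.

It is natural to expect that varying $c$ and $L$ produces an affine braid group action on the categories $D(\Gr^{\ul},\sE)$. To prove this one would need to locate the roots of the polynomials $b$ in Lemma \ref{lem:bfunction}, whereas we only bound their number. One also expects an equivariant, perversely exotic variant, obtained by placing the perverse coherent t-structure of \cite{AB} on $\Gr^\lambda$. We have not pursued either direction here.

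\appendix

\section{A finiteness lemma for centers}

The following lemma is in the spirit of the results of Brown and Gordon on Poisson algebras with finitely many symplectic leaves \cite{BG}. Let $K$ be an algebraically closed field of characteristic zero.

\begin{Lemma}\label{lem:center}
Let $Q$ be a nonnegatively filtered $K$-algebra in which commutators lower degree by $w>0$. Suppose that the Poisson algebra $P=\gr Q$ is finitely generated, and that $\Spec P/\fp$ is generically symplectic for every Poisson prime $\fp$. Then the center of $Q$ is finite dimensional.
\end{Lemma}
\begin{proof}
The symbol of a central element is Poisson central. So it suffices to show that every finitely generated Poisson $P$-module $E$ has a finite dimensional space of invariants
$$\{e \in E : \{f,e\}=0 \text{ for all } f \in P\}.$$

Let $\fp$ be maximal among the associated primes of $E$. In characteristic zero it is a Poisson ideal. Its annihilator in $E$ is a nonzero Poisson submodule which is torsion free over $P/\fp$. Taking invariants is left exact. So by Noetherian induction we may assume that $E$ is a torsion free $P/\fp$-module.

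Let $e_1,\dots,e_l$ be invariant elements satisfying a minimal linear relation $e_1=\sum_{i>1}c_ie_i$ over $\Frac(P/\fp)$. Applying $\{f,-\}$ shows that each $c_i$ is Poisson central in this field. Since $\Spec P/\fp$ is generically symplectic, $c_i \in K$. Hence the dimension of the space of invariants is at most the rank of $E$.
\end{proof}

\end{document}
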